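\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ai}{\ensuremath{A_\infty}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\Sym}{Sym}
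\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\begin{abstract}
Kontsevich's construction turns an $\ai$-algebra with an invariant inner product into cohomology classes on moduli spaces of curves. The classes identified so far are tautological. We let a finite cyclic group act on the algebra, rescaling its inner product, and prove that a two-dimensional algebra then yields non-tautological classes on finite covers of moduli spaces in every genus. Their counterparts for closed surfaces are Fourier coefficients of Witten's $r$-spin class. Consequently Witten's class is not tautological on the space of smooth unmarked $r$-spin curves whenever $r\geq 3$, $g>1$ and $g\equiv 1 \bmod r$. Taking $r=3$ gives a subgroup of finite index in the mapping class group with at least $3^{2g}-1$ new rational cohomology classes in degree $(2g-2)/3$, which lies within Harer's stable range.
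\end{abstract}
\title{Non-tautological characteristic classes of $\ai$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$\ai$-algebra, graph homology, tautological class, spin curve, mapping class group.}
\subjclass[2020]{14H10, 14N35, 18G85, 57K20.}
\maketitle
\tableofcontents

\section{Introduction}

In \cite{Kon} Kontsevich showed how to contract the structure tensors of a symplectic $\ai$-algebra along the edges of ribbon graphs so as to obtain cohomology classes on the moduli spaces $\cM_{g,n}$. Hamilton and Lazarev \cite{HL} interpreted the result as a characteristic class of the algebra and proved that it is a homotopy invariant. The appeal of the construction is that it produces, from a finite-dimensional object, classes in cohomology groups about which little is known.

The classes identified in this way have nevertheless been familiar ones. Igusa \cite{Igu} and Mondello \cite{Mon} proved that Kontsevich's examples give polynomials in the Miller-Morita-Mumford classes, and Morita \cite{Mor} observed that the other explicit cocycles then available were tautological as well. One would like to know whether a finite-dimensional $\ai$-algebra can see anything else.

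We show that it can, provided that one passes to a finite cover of the moduli space. For $r\geq 3$ let $A_r$ be the algebra spanned by a unit and an odd element $\theta$, with $\theta^2=0$ and the single higher product
\[ m_r(\theta,\ldots,\theta)=1. \]
The $r$th roots of unity act on $A_r$ and rescale its inner product. This symmetry allows us to evaluate $A_r$ on ribbon graphs equipped with a cyclic cover. The outcome is a class of degree $(2g-2+n)(r-2)/r$ on a moduli space of cyclic covers. Our main result, Theorem \ref{thm_main}, gives infinitely many such spaces in every genus on which this class is nonzero and is not pulled back from $\cM_{g,n}$. In particular it is not tautological. We do not settle the question in its original form: our classes have zero transfer to $\cM_{g,n}$, and we do not know whether the untwisted classes of \cite{Kon} and \cite{HL} are always tautological.

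The proof rests on a second description of the class, which makes no use of graphs and applies to closed surfaces too. This leads to two applications. The first concerns Witten's class \cite{Wit}, \cite{PV} on the moduli space $\cM_g^{1/r}$ of $r$-spin curves. Pandharipande, Pixton and Zvonkine \cite{PPZ} proved that its push-forward to the moduli space of stable curves is tautological. Gu\'er\'e \cite{Gue} found a tautological formula, valid before push-forward, for its product with $\lambda_g$. Pandharipande \cite[Question 19]{Pan} has asked for a formula for the class itself. Theorem \ref{thm_witten} shows that no such formula can consist of tautological classes, even for smooth curves with no marked points. This holds for every $r\geq 3$ and every $g>1$ congruent to $1$ modulo $r$.

The second application concerns stability. In degrees at most $(2g-2)/3$ the rational cohomology of the mapping class group $\Mod_g$ consists of polynomials in the classes $\kappa_i$, cf. \cite{MW}, \cite{Bol}, \cite{RW1}. In smaller ranges the same is true of the $r$-spin subgroups \cite{RW2} and of the level subgroups \cite{Put}. Theorem \ref{thm_stable} shows that Harer's range is not inherited by subgroups of finite index: if $g\geq 4$ and $g\equiv 1\bmod 3$, one such subgroup has at least $3^{2g}-1$ further classes in degree $(2g-2)/3$. For large $g$, the earlier non-tautological classes on $\cM_g$ and its finite covers that are known to us, such as those of \cite{vZ}, \cite{CGP} and \cite{FP}, have degree at least $2g-2$.

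Several ingredients are borrowed. The second description of our class is a version, for cyclic covers, of the twisted Morita-Mumford classes of Kawazumi and Morita \cite{Kaw}, \cite{KM}. For $r=3$ and in the absence of a cover, the weight that we attach to a vertex is the cocycle of Morita and Penner \cite{MP}. The link with spin curves uses Schoen's cycle \cite{Sch}. Graber and Pandharipande \cite{GP} detected non-tautological classes by means of holomorphic forms on a boundary stratum, and our proof has the same flavour. In genus zero, classes with rank one coefficients and the same slope $(r-2)/r$ appear in the cohomology of braid groups \cite{DPS}.

Here is the plan. Section \ref{sec_graph} describes moduli spaces of cyclic covers and their graph complexes, and section \ref{sec_alg} defines and computes the partition function of $A_r$. Section \ref{sec_classes} gives the second construction and compares it with the first. The nonvanishing theorem is proved in section \ref{sec_nonzero}. Section \ref{sec_spin} contains the applications.

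\subsection{Notation and conventions}

Throughout, $r\geq 3$ is an integer, $\zeta:=e^{2\pi i/r}$ and $G\subset\C^*$ is the group generated by $\zeta$. A \emph{cover} is a principal $G$-bundle. It determines a local system $L$ of complex lines, together with a trivialisation of $L^{\otimes r}$. Moduli spaces are regarded as orbifolds, and cohomology has complex coefficients unless others are indicated.

We use the Koszul rule of signs. For a vector space $V$, the line $\det V$ has the parity of $\dim V$. For a cell $K$, the line $\ori(K)$ spanned by its orientations has the parity of $\dim K$. When we multiply differential forms with values in an exterior algebra $\Lambda^\bullet V$, the elements of $V$ count as odd. A $V$-valued $1$-form is therefore even, and its powers need not vanish.

\section{Covers and ribbon graphs} \label{sec_graph}

This section introduces the moduli spaces on which our classes live and the local system in which they take values. We then recall how ribbon graphs compute the corresponding cohomology.

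\subsection{Families of covers}

\begin{defi}
A \emph{family} over $B$ is a locally trivial bundle $\pi:\cC\to B$ of oriented surfaces of finite type without boundary, together with a cover of $\cC$ which is connected over every component of every fibre. The fibres may be noncompact or disconnected. We denote by $\bH$ the local system on $B$ with fibres $H^1_c(\cC_b;L)$.
\end{defi}

Since $L$ is nontrivial on each component of $\cC_b$, the groups $H^0_c(\cC_b;L)$ and $H^2_c(\cC_b;L)$ vanish. Hence $\bH$ has rank
\[ N:=-\chi(\cC_b). \]
Moreover, for any local system $E$ on $B$ the Leray spectral sequence gives
\begin{equation} \label{eqn_leray}
H^1_\pi(\cC;\pi^*E\otimes L)=H^0(B;E\otimes\bH),
\end{equation}
where the subscript indicates supports which are proper over $B$. If $L$ has nontrivial monodromy around every end of the fibre, the conditions on supports make no difference.

\begin{defi}
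Let $n=n_++n_-$ and suppose that $2g-2+n>0$. We write $\cH=\cH_{g,n_+,n_-}$ for the moduli space of smooth curves of genus $g$ with $n$ labelled punctures, equipped with a connected cover. The monodromy is required to be $\zeta$ around each of the first $n_+$ punctures and $\zeta^{-1}$ around each of the others.
\end{defi}

The space $\cH$ is proper and \'etale over $\cM_{g,n}$. When it is nonempty it is connected, by Nielsen's classification of cyclic actions on surfaces \cite{Nie}. It carries a universal family, for which $N=2g-2+n$.

\begin{lemma} \label{lem_finite}
The local system $\det\bH$ on $\cH$ has finite monodromy.
\end{lemma}

\begin{proof}
The local system $\bH$ is defined over $\Z[\zeta]$, so the monodromy of $\det\bH$ takes values in $\Z[\zeta]$. By Poincar\'e duality, each Galois conjugate of $\bH$ carries a flat nondegenerate skew-Hermitian form. All the conjugates of a monodromy value therefore have modulus one. By Kronecker's theorem the value is one of the finitely many roots of unity in $\Q(\zeta)$.
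\end{proof}

\subsection{The graph complex}

Let $I$ be a cyclically ordered set with $j\geq 3$ elements. The \emph{associahedron} $K_I$ is the space of planar trees with leaves $I$ whose internal edges have lengths in $[0,1]$, an edge of length zero being contracted. It is a cell of dimension $j-3$. A generator of the rotation group of $I$ acts on $\ori(K_I)$ by $(-1)^{j-1}$. For a ribbon graph $\Gamma$, whose vertices are always at least trivalent, we set
\[ K_\Gamma:=\prod_v K_{I(v)}, \]
where $I(v)$ is the set of half-edges at the vertex $v$.

Suppose that $n>0$ and fix a covered surface $\Sigma$ of the type parametrised by $\cH$. Let $\cK$ be the space of isotopy classes of metric ribbon graphs embedded in $\Sigma$ as deformation retracts, such that all edges have length at most $1$ and those of length less than $1$ form a forest. This is the usual spine of Teichm\"uller space \cite{Har}. It is contractible, and the orbifold fundamental group of $\cH$ acts on it with finite stabilisers. Collapsing the forest decomposes $\cK$ into cells $K_\Gamma$, one for each embedded ribbon graph $\Gamma$.

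\begin{defi}
The \emph{graph complex} of $\cH$ is the complex of equivariant cellular cochains on $\cK$ with values in $\det\bH^*$. Thus a cochain assigns to each covered ribbon graph $\Gamma$ a linear map
\[ \ori(K_\Gamma)\otimes\det\bH\to\C, \]
compatibly with isomorphisms. The cohomology of this complex is $H^\bullet(\cH;\det\bH^*)$.
\end{defi}

Poincar\'e duality identifies $\bH$ with $H_1(\Gamma;L)$, so we have an exact sequence
\begin{equation} \label{eqn_chains}
0\to\bH\to C_1(\Gamma;L)\to C_0(\Gamma;L)\to 0.
\end{equation}
A $1$-chain has an outgoing flow along each half-edge. This gives maps $C_1(\Gamma;L)\to\C^{I(v)}\otimes L_v$, and we take the boundary map in \eqref{eqn_chains} to be the sum of the flows at each vertex. Let $U_I\subset\C^I$ be the subspace of vectors whose coordinates add up to zero. We obtain maps
\begin{equation} \label{eqn_flow}
\bH\to U_v:=U_{I(v)}\otimes L_v.
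\end{equation}
In terms of $H^1_c(\Sigma;L)$, these record the integrals of a class along the sides of the ideal polygon dual to $v$.

\section{$\ai$-algebras} \label{sec_alg}

This section adapts the partition function of \cite{Kon} and \cite{HL} to algebras with a symmetry. For the algebra $A_r$ it turns out to be a determinant.

\subsection{Equivariant algebras}

Let $\Lambda$ be the odd line, on which $G$ acts by scalar multiplication.

\begin{defi}
An \emph{equivariant symplectic $\ai$-algebra} is a finite-dimensional minimal $\Z/2$-graded $\ai$-algebra $A$ on which $G$ acts by strict automorphisms, together with an even, equivariant, nondegenerate symmetric pairing $\langle-,-\rangle:A\otimes A\to\Lambda$. We require that a cyclic shift of the arguments multiply the tensor
\[ h_j(a_1,\ldots,a_j):=\langle m_{j-1}(a_1,\ldots,a_{j-1}),a_j\rangle \]
by $(-1)^{j-1}$, in addition to the Koszul sign.
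\end{defi}

If we forget the group, this is a symplectic $\ai$-algebra with an odd inner product. The last condition says that $h_j$ defines an even map
\[ h_I:\ori(K_I)\otimes A^{\otimes I}\to\Lambda \]
for every cyclically ordered set $I$ with $j$ elements. The inverse of the pairing is an even map $\Lambda\to A\otimes A$, which is skew-symmetric because $\Lambda$ is odd.

\begin{example}
Let $A_r:=\C\oplus\Lambda$ be the exterior algebra on a generator $\theta\in\Lambda$. Put $m_r(\theta,\ldots,\theta):=1$ and let all other higher products of the basis elements $1$ and $\theta$ vanish. This is the minimal model for the endomorphisms of the residue field in the category of matrix factorisations of $x^r$, cf. \cite{Dyc}. The pairing is the product followed by the projection onto $\Lambda$, and its inverse is
\[ \theta\mapsto\theta\otimes 1-1\otimes\theta. \]
Only two of the tensors $h_j$ are nonzero. The tensor $h_3$ is the triple product followed by the projection onto $\Lambda$. The tensor $h_{r+1}$ sends $\theta^{\otimes(r+1)}$ to $\theta$ and kills the other monomials.
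\end{example}

\subsection{Partition functions}

A cover of a ribbon graph $\Gamma$ turns the $G$-modules $A$ and $\Lambda$ into local systems on $\Gamma$. The second of these is $L$ with its parity reversed.

\begin{defi}
Place the inverse of the pairing on each edge of $\Gamma$ and the tensor $h_{I(v)}$ at each vertex $v$. Contracting along the half-edges gives a map
\[ \ori(K_\Gamma)\otimes\det C_1(\Gamma;L)\to\det C_0(\Gamma;L). \]
By \eqref{eqn_chains} this is the same as a map $Z_A(\Gamma):\ori(K_\Gamma)\otimes\det\bH\to\C$. The cochain $Z_A$ is called the \emph{partition function} of $A$.
\end{defi}

\begin{rem}
Kontsevich's proof that a partition function is a cocycle examines one vertex at a time. A cover is trivial near a vertex, so that proof applies here. We shall not rely on it, since in the cases that concern us the cocycle property follows from Theorems \ref{thm_compare} and \ref{thm_nonzero}.
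\end{rem}

When $I$ has $r+1$ elements, the tensor $h_I$ of the algebra $A_r$ is an isomorphism $\ori(K_I)\otimes\det\C^I\to\Lambda$. In view of the exact sequence $0\to U_I\to\C^I\to\C\to 0$, it amounts to an isomorphism
\[ u_I:\ori(K_I)\otimes\det U_I\to\C. \]
Since $U_I$ has dimension $r$ and $L^{\otimes r}$ is trivialised, we have $\det U_v=\det U_{I(v)}$ at a vertex of valency $r+1$.

\begin{prop} \label{prop_det}
The map $Z_{A_r}(\Gamma)$ vanishes unless $\Gamma$ has exactly $N/r$ vertices of valency $r+1$ and all of its other vertices are trivalent. In that case it is the determinant of the map
\[ \bH\to\bigoplus_{|I(v)|=r+1}U_v \]
given by \eqref{eqn_flow}, followed by $\bigotimes_v u_{I(v)}$.
\end{prop}

\begin{proof}
We may assume that every valency is $3$ or $r+1$. The tensor product of the copies of $A_r$ attached to the half-edges is the exterior algebra of $\bigoplus_v\C^{I(v)}\otimes L_v$. The product of the edge tensors is the map from $\det C_1(\Gamma;L)$ to this exterior algebra induced by the flows. At a trivalent vertex we apply the map of exterior algebras induced by the sum $\C^3\otimes L_v\to L_v$ and take the top degree. At any other vertex we just take the top degree. The contraction is therefore the determinant of
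\[ C_1(\Gamma;L)\to\bigoplus_{|I(v)|=3}L_v\ \oplus\bigoplus_{|I(v)|=r+1}\C^{I(v)}\otimes L_v, \]
understood to be zero if the dimensions differ. This map sends $\bH$ into $\bigoplus U_v$ and induces the identity on the common quotient $C_0(\Gamma;L)$. The result follows.
\end{proof}

\section{Constructing classes from families of covers} \label{sec_classes}

We now attach a cohomology class to an arbitrary family by integrating along its fibres. We then prove that on $\cH$ this class is a multiple of the partition function of $A_r$.

\subsection{The canonical form}

\begin{defi}
Given a family $\pi:\cC\to B$, let
\[ \xi\in H^1_\pi(\cC;\pi^*\bH^*\otimes L) \]
be the class which corresponds under \eqref{eqn_leray} to the identity of $\bH$. Using the trivialisation of $L^{\otimes r}$, put
\[ \mu:=\pi_*(\xi^r)\in H^{r-2}(B;\Lambda^r\bH^*). \]
If $N=kr$, we define
\[ w:=\mu^k\in H^{k(r-2)}(B;\det\bH^*). \]
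\end{defi}

These classes are natural under pull-back of families. They are also unaffected by cutting the fibres along curves on which the cover is nontrivial.

\begin{lemma} \label{lem_cut}
Let $\cC_1,\ldots,\cC_j$ be disjoint open subfamilies of $\cC$. Suppose that the complement of their union in each fibre is a disjoint union of circles and closed half-infinite cylinders, around each of which $L$ has nontrivial monodromy. Then $\bH=\bigoplus_l\bH_l$ and $\mu=\sum_l\mu_l$.
\end{lemma}

\begin{proof}
The compactly supported cohomology of $L$ on the complement vanishes. Extension by zero is therefore an isomorphism $\bigoplus_l\bH_l\to\bH$. By \eqref{eqn_leray}, the class $\xi$ is the sum of the extensions by zero of the classes $\xi_l$. These have disjoint supports, so $\xi^r=\sum_l\xi_l^r$.
\end{proof}

\subsection{Comparison with the partition function}

\begin{theorem} \label{thm_compare}
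Suppose that $n>0$ and $2g-2+n=kr$. The class $w$ of the universal family over $\cH$ is represented in the graph complex by a constant multiple of $Z_{A_r}$.
\end{theorem}

\begin{proof}
Over $\cK$, the universal surface is obtained by attaching a half-infinite cylinder to each boundary cycle of the metric graph. Let $s\geq 0$ denote the height along these cylinders. The universal covering of the surface is then a planar tree with a half-plane attached along each of its boundary lines. We call these lines \emph{corners}.

Trivialise $L$ on the universal covering. A compactly supported representative of $\alpha\in\bH$ lifts to an exact form $df_\alpha$, and $f_\alpha$ takes a constant value $f_\alpha(c)$ far up the half-plane of each corner $c$. Fix a corner $c_0$ and let $\Phi(c)\in\bH^*$ be the functional $\alpha\mapsto f_\alpha(c)-f_\alpha(c_0)$. For a point $x$ of the tree, set
\[ b_c(x):=\max\left(0,\tfrac12-\dist(x,c)\right),\qquad \Phi(x):=\frac{\sum_c b_c(x)\Phi(c)}{\sum_c b_c(x)}. \]
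On the half-plane of $c$, set $\Phi(x,s):=(1-s)\Phi(x)+s\Phi(c)$ for $s\leq 1$ and $\Phi(x,s):=\Phi(c)$ for $s\geq 1$.

The function $\Phi$ is continuous and piecewise smooth in the point and in the edge lengths. Changing $c_0$ adds a constant to it. Hence $d\Phi$ descends to an equivariant closed form on the universal surface, with values in $\bH^*\otimes L$ and with support proper over $\cK$. Its integral along an arc joining two punctures is the functional `integrate along this arc'. Such functionals span $\bH^*$, so $d\Phi$ represents $\xi$. We obtain a cellular cocycle representing $w$ by integrating $(\pi_*(d\Phi)^r)^k$ over the cells $K_\Gamma$.

Over $K_\Gamma$ the edges of $\Gamma$ have length $1$. Cut the surface along the dual arcs through their midpoints, obtaining one polygon for each vertex $v$. A corner which does not belong to the polygon of $v$ is at distance at least $\frac12$ from the part of the tree inside that polygon. On this polygon, therefore, $d\Phi$ depends on the base only through the factor $K_{I(v)}$. It is the image, under the transpose of \eqref{eqn_flow}, of a $U_{I(v)}^*$-valued form which depends only on the cyclically ordered set $I(v)$. Consequently
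\[ \pi_*(d\Phi)^r=\sum_v\mu_v, \]
where $\mu_v$ is an $(r-2)$-form on $K_{I(v)}$ with values in $\Lambda^rU_v^*$.

The forms $\mu_v$ are even, so they commute. A monomial $\prod_v\mu_v^{k_v}$ can have nonzero integral over $K_\Gamma$ only if, for every vertex,
\[ k_v(r-2)=|I(v)|-3\qquad\text{and}\qquad k_vr\leq\dim U_v=|I(v)|-1. \]
Subtracting gives $k_v\leq 1$. Thus $k$ of the vertices must have valency $r+1$ and the rest must be trivalent. At a vertex of valency $r+1$, the integral of $\mu_v$ is a linear functional on the line $\ori(K_{I(v)})\otimes\det U_{I(v)}$. It equals $c\,u_{I(v)}$ for a constant $c$ depending only on $r$. By Fubini's theorem and Proposition \ref{prop_det}, our cocycle is $k!\,c^kZ_{A_r}$, up to a sign which depends only on $k$ and $r$.
\end{proof}

\section{Nontriviality of the classes} \label{sec_nonzero}

This section proves that $w$ does not vanish. We begin with a holomorphic form attached to $r$ points on a sphere. Next we show that this form computes $\mu$ for $r$ points in an annulus. Finally we assemble a surface of any genus from such annuli.

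For a point $(z_1,\ldots,z_r)$ of the ordered configuration space $\Conf_r(\C)$, we write
\[ f(z):=\prod_{i=1}^r(z-z_i). \]

\subsection{Points on a sphere}

Consider the family over $\Conf_r(\C)$ with fibres $\PP^1\setminus\{z_1,\ldots,z_r\}$ and cover $y^r=f(z)^{\pm1}$. This cover is unramified at $z=\infty$. We trivialise it there by the branch on which $y$ is asymptotic to $z^{\pm1}$. Denote the local system and the canonical class of this family by $\bH'$ and $\xi'$. The rank of $\bH'$ is $r-2$. Restricting $\xi'$ to the section at infinity gives a class
\[ \varepsilon\in H^1(\Conf_r(\C);\bH'^*). \]

\begin{prop} \label{prop_sphere}
The class $\varepsilon^{r-2}\in H^{r-2}(\Conf_r(\C);\det\bH'^*)$ is nonzero, and the local system $\det\bH'$ is nontrivial.
\end{prop}

\begin{proof}
The two choices of sign give complex conjugate local systems. We may therefore suppose that an $L$-valued form is $y=f^{1/r}$ times a single-valued form. Put $\omega_i:=d\log(z-z_i)$ and $\omega_{ij}:=d\log(z_i-z_j)$. Given local functions $a_1,\ldots,a_r$ on the base, consider
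\[ \xi_a:=y\sum_i a_i\omega_i. \]
We have $dy=\frac{y}{r}\sum_j\omega_j$ and $\omega_j\wedge\omega_i=\omega_{ij}\wedge(\omega_i-\omega_j)$. It follows that $\xi_a$ is closed provided that
\begin{equation} \label{eqn_KZ}
da_i=-\frac1r\sum_{j\neq i}(a_i-a_j)\omega_{ij},\qquad i=1,\ldots,r.
\end{equation}
This is the Knizhnik-Zamolodchikov system for the permutation representation, and it is integrable. Its solutions satisfy
\[ d\Big(\sum_i a_i\Big)=0,\qquad d\Big(\sum_i a_iz_i\Big)=\frac1r\Big(\sum_i a_i\Big)\sum_j dz_j. \]
The solutions with $\sum a_i=\sum a_iz_i=0$ therefore form a local system $V$ of rank $r-2$.

Let $a$ be a local section of $V$ and put $t:=1/z$. Then
\[ \sum_i a_i\omega_i=-\sum_i a_i\,\frac{z_i\,dt+t\,dz_i}{1-z_it}. \]
The right-hand side is divisible by $t$. Hence $\xi_a$ extends across the section $t=0$, and its restriction to that section is $-\sum_i a_i\,dz_i$. On each fibre, $\xi_a$ is a holomorphic differential on the compact curve $y^r=f(z)$. It is nonzero when $a\neq 0$, and then its cohomology class is nonzero. Comparing ranks, we see that $a\mapsto\xi_a$ identifies $V$ with $\bH'$. By \eqref{eqn_leray} the forms $\xi_a$ together represent $\xi'$. Thus $\varepsilon$ is represented by
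\[ a\mapsto-\sum_i a_i\,dz_i. \]

Taking the trace in \eqref{eqn_KZ} shows that the determinant of a basis of solutions is a nonzero constant times $\prod_{i<j}(z_i-z_j)^{-2/r}$. Choose a basis of $V$ and complete it by two solutions, one with $\sum a_i=0$ and $\sum a_iz_i=1$ and one with $\sum a_i=1$. We find that on the slice $z_1=0$, $z_2=1$, the value of $\varepsilon^{r-2}$ on a flat generator of $\det V$ is a nonzero constant times
\begin{equation} \label{eqn_Omega}
\Omega:=\prod_{i<j}(z_i-z_j)^{-2/r}\,dz_3\wedge\cdots\wedge dz_r.
\end{equation}
In particular the monodromy of $\det\bH'$ around a diagonal is $\zeta^{\pm2}$, which differs from $1$.

The slice is the moduli space $\cM_{0,r+1}$, the last marked point being $\infty$. Up to sign, $\Omega$ is obtained from $\prod_{i<j}(z_i-z_j)^{-2/r}dz_1\wedge\cdots\wedge dz_r$ by contracting with the generators of translations and dilations. The contracted form is affine invariant, so $\Omega$ is symmetric in $z_1,\ldots,z_r$ up to constant factors. Each boundary divisor of $\overline{\cM}_{0,r+1}$ corresponds to the collision of $j$ of these points, where $2\leq j\leq r-1$. By symmetry we may suppose that $z_1$ is among them and that $z_2$ is not. The order of $\Omega$ along the divisor is then
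\[ j-2-\frac{j(j-1)}{r}=(j-1)\Big(1-\frac{j}{r}\Big)-1>-1. \]
Hence $\Omega$ is square integrable.

Let $Y$ be a finite unramified covering of $\cM_{0,r+1}$ on which $\Omega$ is single-valued. Being square integrable, $\Omega$ extends to a holomorphic form on a smooth projective compactification of $Y$. A nonzero holomorphic form on a smooth projective variety has nonzero cohomology class on every dense Zariski open subset \cite[3.2.13 and 3.2.14]{Del}. Therefore the pull-back of $\varepsilon^{r-2}$ to $Y$ is nonzero.
\end{proof}

\begin{rem}
The form \eqref{eqn_Omega} is the volume form of a well-known flat structure on $\cM_{0,r+1}$, namely the parabolic case of the Lauricella system, cf. \cite{CHL}. For $r=3$ it is the invariant differential on the Fermat cubic.
\end{rem}

\subsection{Points in an annulus}

Let $F\subset\C^*$ be an open annulus centred at the origin, let $D\subset F$ be a closed round disc and let $B$ be the configuration space of $r$ ordered points in the interior of $D$. The inclusion $B\to\Conf_r(\C)$ is a homotopy equivalence. If $c$ is the centre of $D$, then outside $D$ the polynomial $f$ has the preferred root
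\begin{equation} \label{eqn_root}
f(z)^{1/r}=(z-c)\prod_i\Big(1-\frac{z_i-c}{z-c}\Big)^{1/r}.
\end{equation}

\begin{prop} \label{prop_annulus}
Consider the family over $B$ with fibres $F\setminus\{z_1,\ldots,z_r\}$ and cover $y^r=zf(z)^{\pm1}$. Its local system $\bH$ has rank $r$, and there is an isomorphism $\det\bH\cong\det\bH'$ under which
\[ \mu=\pm r\,\varepsilon^{r-2}. \]
\end{prop}

\begin{proof}
Let $D'\subset F$ be a slightly larger open disc concentric with $D$, and let $T:=D'\setminus D$. Give the collar $T$ an angular form $d\vartheta$ of total period one. By \eqref{eqn_root}, the local system $L$ on $B\times(F\setminus D)$ is pulled back from $F\setminus D$. A choice of $z^{1/r}$ on $D'$ trivialises it on $B\times T$. Choose a radial function $\phi$ on $T$ which equals $1$ near the inner edge and $0$ near the outer edge, and extend it by zero to $F\setminus D$. Let $T_0\subset T$ be a closed concentric annulus whose interior contains the support of $d\phi$.

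The form $d\phi$ defines a flat section $\nu$ of $\bH$. Integration around $T$ defines a flat section $\ell$ of $\bH^*$, and $\ell(\nu)=0$. Take an arc which runs from $z_1$ to an end of $F$ and crosses $T$ once. Integrating along it shows that $\nu\neq 0$. Its Poincar\'e dual lies in $H^1(\cC_b;L)=H^1_c(\cC_b;L)$ and shows that $\ell\neq 0$. Let $\bK\subset\bH^*$ be the annihilator of $\nu$. Choose a smooth section $e$ of $\bH^*$ with $e(\nu)=1$, and let $\beta:=de$. This is a closed $\bK$-valued $1$-form on $B$.

We now normalise a representative of $\xi$. By \eqref{eqn_leray}, the form $\xi(\nu)$ differs from $d\phi$ by an exact form $du$. Subtracting $d(ue)$ from $\xi$, we may assume that $\xi(\nu)=d\phi$. Then $\xi-d(\phi e)$ is a closed $\bK\otimes L$-valued form on $B\times(F\setminus D)$. Since $H^0(F\setminus D;L)=0$, its class lies in the K\"unneth summand
\[ H^0(B;\bK)\otimes H^1(F\setminus D;L). \]
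Its restriction to $B\times T$ is therefore cohomologous to $\ell\,d\vartheta$. After subtracting the differential of a $\bK$-valued function with support in $B\times T$ and proper over $B$, we may assume that
\begin{equation} \label{eqn_normal}
\xi=\ell\,d\vartheta+e\,d\phi+\phi\beta\qquad\text{on }B\times T_0.
\end{equation}
Outside $B\times T_0$ the form $\xi$ takes values in $\bK$. As $\bK$ has rank $r-1$, the form $\xi^r$ vanishes there. Integrating the $r$th power of \eqref{eqn_normal} over $T_0$ gives
\begin{equation} \label{eqn_mu}
\mu=\pm r(r-1)\int_0^1\phi^{r-2}d\phi\cdot e\,\ell\,\beta^{r-2}=\pm r\,e\,\ell\,\beta^{r-2}.
\end{equation}
This expression depends only on the image $\bar\beta$ of $\beta$ in $\bK/\C\ell$. Multiplication by $e\,\ell$ is a flat isomorphism from $\det(\bK/\C\ell)$ to $\det\bH^*$.

It remains to identify $\bar\beta$. Restrict $\xi$ to a disc whose boundary lies in the part of $T_0$ where $\phi=1$, and reduce it modulo $\ell$. Near the boundary of the disc the result equals $\bar\beta$. We may thus extend it by $\bar\beta$ over the rest of $\PP^1$, obtaining a closed $(\bK/\C\ell)\otimes L$-valued form on the family of Proposition \ref{prop_sphere}. Its class on the fibres is a flat map
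\[ (\bK/\C\ell)^*=\ker\ell/\C\nu\to\bH'. \]
A class in $\bH'$ is determined by its restriction to the punctured disc, and it has a representative with compact support in the interior of the punctured disc. Extending this representative by zero to $F$ shows that our map is surjective. Both sides have rank $r-2$, so it is an isomorphism. By \eqref{eqn_leray} the extended form represents $\xi'$. Its value at infinity is $\bar\beta$, whence $[\bar\beta]=\varepsilon$. Together with \eqref{eqn_mu} this proves the proposition.
\end{proof}

\subsection{Surfaces of arbitrary genus}

For the remainder of this section we assume that
\begin{equation} \label{eqn_cong}
n_+\equiv n_-\equiv 1-g \pmod r,\qquad 2g-2+n>0.
\end{equation}
Then $p:=(g-1+n_+)/r$ and $q:=(g-1+n_-)/r$ are nonnegative integers, and $N=kr$ with $k=p+q$.

\begin{theorem} \label{thm_nonzero}
Under the assumption \eqref{eqn_cong}, the class $w\in H^{k(r-2)}(\cH;\det\bH^*)$ is nonzero and the local system $\det\bH$ is nontrivial. This includes the case $n=0$.
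\end{theorem}

\begin{proof}
By naturality it suffices to exhibit one family with both properties. Divide $\C^*$ by concentric circles into annuli $F_1,\ldots,F_k$ and choose a disc $D_l$ in each of them. Let $B_l$ be the configuration space of $r$ points in the interior of $D_l$, and let $f_l$ be the corresponding polynomial. Over $B:=B_1\times\cdots\times B_k$ consider the cover
\[ y^r=R(z),\qquad R(z):=z\,\frac{f_1(z)\cdots f_p(z)}{f_{p+1}(z)\cdots f_k(z)} \]
of the sphere punctured at the zeros and poles of $R$. There are $1+pr=g+n_+$ punctures with monodromy $\zeta$, including $0$. There are $1+qr=g+n_-$ punctures with monodromy $\zeta^{-1}$, including $\infty$.

The monodromy around each dividing circle is $\zeta$. By \eqref{eqn_root}, the restriction of the family to $F_l$ is pulled back from the family over $B_l$ considered in Proposition \ref{prop_annulus}. Lemma \ref{lem_cut} gives $\bH=\bigoplus_l\bH_l$ and $\mu=\sum_l\mu_l$. Since $\bH_l$ has rank $r$ we have $\mu_l^2=0$, and so
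\[ w=k!\,\mu_1\times\cdots\times\mu_k. \]
This class is nonzero by Propositions \ref{prop_sphere} and \ref{prop_annulus} and the K\"unneth theorem. The same propositions show that $\det\bH=\bigotimes_l\det\bH_l$ is nontrivial.

Next we raise the genus. At each zero of $R$ in $\C$, the function $R$ is a local coordinate. At each pole in $\C$, the function $1/R$ is one. At infinity we use $z^{r(p-q)}/R$. In these coordinates $t$, which are defined over all of $B$, the cover is $y^r=t$ at the punctures of the first kind and $y^r=1/t$ at those of the second kind.

Choose $g$ disjoint pairs, each consisting of one puncture of either kind, with coordinates $t$ and $t'$. Plumb each pair by the equation $tt'=\delta$, where $\delta$ is a sufficiently small positive smooth function on $B$. The covers are glued by rescaling $y$ by $\delta^{1/r}$. We obtain a family over $B$ of the type parametrised by $\cH$. The complement of the $g$ plumbing circles is an open subfamily of both the old family and the new one, and Lemma \ref{lem_cut} applies to both inclusions. Hence $\bH$ and $w$ are unchanged.
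\end{proof}

By Lemma \ref{lem_finite}, the kernel of the monodromy of $\det\bH$ defines a finite cyclic covering $\widetilde{\cH}\to\cH$. A class with coefficients in $\det\bH^*$ pulls back to an ordinary cohomology class on $\widetilde{\cH}$, well defined up to a nonzero scalar.

\begin{theorem} \label{thm_main}
Assume \eqref{eqn_cong} and let $n>0$. The partition function of $A_r$ defines a nonzero class in $H^{k(r-2)}(\widetilde{\cH})$ which does not lie in the image of $H^\bullet(\cM_{g,n})$. In particular it is not a polynomial in the classes $\kappa_i$ and $\psi_j$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm_nonzero}, the constant in Theorem \ref{thm_compare} is nonzero. So $Z_{A_r}$ is a cocycle representing a nonzero multiple of $w$. Pull-back to a finite covering is injective. The deck group of $\widetilde{\cH}\to\cH$ acts on the resulting class by a nontrivial character, whereas it fixes every class coming from $\cM_{g,n}$.
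\end{proof}

\begin{rem}
Here is a numerical check, which is not used elsewhere. Take $r=3$ and $n=0$, and let bars denote the classes attached to $L^{-1}$. The Poincar\'e pairing of $\xi$ with $\bar\xi$ on $\cC\times_B\cC$ is, up to sign, the class of the diagonal. The pairing of $\mu^j$ with $\bar\mu^j$ is thus a sum over bipartite trivalent graphs with $2j$ vertices, in which a component with $2i$ vertices contributes $(-1)^{i+1}\kappa_i$.

For $g=4$ and $j=2$ we get $w\bar w=\pm72(\kappa_1^2-9\kappa_2)$. By the relation $3\kappa_1^2=32\kappa_2$ of \cite{Fab}, this is $\pm120\kappa_2$. It is nonzero, in agreement with Theorem \ref{thm_nonzero}. For $g=5$ the rank of $\bH$ is $8$, so $\mu^3=0$, and the same expansion gives $\kappa_1^3-27\kappa_1\kappa_2+252\kappa_3=0$. This agrees with the relations $\kappa_1^3=288\kappa_3$ and $\kappa_1\kappa_2=20\kappa_3$ of \cite{Fab}.
\end{rem}

\section{Spin curves} \label{sec_spin}

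In this final section the curves are closed. We identify $w$ with a Fourier coefficient of Witten's class and derive the two applications described in the introduction. We assume throughout that $g>1$ and $g\equiv 1\bmod r$, and we put
\[ N=2g-2=kr,\qquad m:=g-1-k. \]
Note that $w$ has degree $k(r-2)=2m$.

\subsection{Witten's class}

An \emph{$r$-spin structure} on a curve is a line bundle $\cS$ with an isomorphism $\cS^{\otimes r}\cong\omega$. We write $\cM_g^{1/r}$ for the moduli space of smooth $r$-spin curves. The isomorphism classes of $r$-spin structures on a given curve form a torsor under the group $J\cong(\Z/r)^{2g}$ of $r$-torsion points of its Jacobian.

Fix a connected orbifold $B$, proper and \'etale over $\cM_g$, whose universal curve $\pi:\cC\to B$ carries an $r$-spin structure $\cS_\sigma$ in each of the $r^{2g}$ classes $\sigma$. A suitable component of a fibre power of $\cM_g^{1/r}$ will do. Since $J$ is trivialised over $B$ and $r\geq 3$, the stabilisers of points of $B$ act trivially on the curves.

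Let $P_\sigma\subset\Sym^k(\cC/B)$ be the space of effective divisors in the class $\sigma$, that is, the scheme-theoretic preimage of the section $\sigma$ under the Abel-Jacobi map. A theorem of Polishchuk \cite{Pol} states that $P_\sigma$ is smooth of dimension $2g-2+k$. We denote the push-forward of its fundamental class by
\[ [P_\sigma]\in H^{2m}(B). \]

We use the topological definition of Witten's class, cf. \cite{Wit}, \cite{PV} and \cite{CLL}; the last of these papers compares the various definitions. Represent $R\pi_*\cS_\sigma$ by a complex of vector bundles $\partial:E_0\to E_1$. This can be done in such a way that there is a fibrewise polynomial map $\tau:E_0\to E_1^*$, homogeneous of degree $r-1$, which satisfies $\tau(a)(\partial a)=0$ and induces the map
\[ H^0(\cS_\sigma)\to H^1(\cS_\sigma)^*=H^0(\cS_\sigma^{\otimes(r-1)}),\qquad a\mapsto a^{r-1}. \]
A Hermitian metric turns $\tau(a)$ into a vector $\bar\tau(a)\in E_1$ orthogonal to $\partial a$. The section $\partial+\bar\tau$ of $E_1$ over the total space of $E_0$ vanishes only along the zero section. Up to a sign convention, \emph{Witten's class} $W_\sigma\in H^{2m}(B;\Q)$ is the integral along the fibres of $E_0$ of the localised Euler class of this section. It is the pull-back, by the map classifying $\cS_\sigma$, of a class $W$ on $\cM_g^{1/r}$.

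The relation between $W$ and the effective locus was studied in \cite{Pol}. We prove the formula that we need.

\begin{lemma} \label{lem_witten}
We have $W_\sigma=c_m(-R\pi_*\cS_\sigma)-r[P_\sigma]$.
\end{lemma}

\begin{proof}
Let $b$ be the rank of $E_1$, let $\varpi:\PP(E_0)\to B$ be the projection and let $M$ be the tautological line bundle on $\PP(E_0)$. The total space of $M$ is the blow-up of $E_0$ along the zero section. Hence $W_\sigma=\varpi_*u$, where $u\in H^{2b-2}(\PP(E_0))$ is the integral along the fibres of $M$ of the localised Euler class of $\partial+\bar\tau$. The zero scheme $P$ of $\partial:M\to E_1$ is a copy of $P_\sigma$, so it is smooth of codimension $b-1$. Since $\varpi_*c_{b-1}(E_1-M)=c_m(E_1-E_0)$, it suffices to prove that
\[ u=c_{b-1}(E_1-M)-r[P]. \]

Near $P$, the vectors $\bar\tau(a)$ span a smooth line subbundle $M'\subset E_1$. It is isomorphic to $M^{1-r}$ and orthogonal to $\partial M$. The restriction of $M^r$ to $P$ is a subbundle of the Hodge bundle, so the stabilisers act trivially on it. It therefore becomes trivial once we remove a nowhere dense closed subvariety of $P$. Removing this subvariety from $\PP(E_0)$ loses no information in degree $2b-2$. We may thus assume that there is a smooth linear isomorphism $v:M\to M'$ on a tubular neighbourhood of $P$.

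Let $\phi\geq 0$ be a function supported in this neighbourhood and equal to $1$ on $P$. The section $\partial+\phi\bar\tau$ also computes $u$, because the linear homotopy from $\partial+\bar\tau$ introduces no new zeros. On the other hand, $\partial+\phi v$ is an injective bundle map, so it computes $c_{b-1}(E_1-M)$. The two sections agree outside the neighbourhood. The difference of the two classes is therefore a combination of the components of $P$, and each coefficient may be calculated on a normal disc.

Near $P$ the map $\partial$ takes values in $\ker\tau$, which has rank $b-1$, and it vanishes transversely as a section of $\ker\tau\otimes M^{-1}$. In coordinates $x\in\C^{b-1}$ on the disc and $t$ on $M$, our sections are
\[ (tx,\phi\,\bar t^{\,r-1})\qquad\text{and}\qquad(tx,\phi\,t). \]
The point $(0,1)$ has $r-1$ preimages under the first, all with negative sign. It has one preimage under the second, with positive sign. The coefficient is $-(r-1)-1=-r$.
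\end{proof}

\subsection{Fourier coefficients}

The ratio of two $r$-spin structures is a line bundle with trivialised $r$th power, and this is the same thing as a cover. Hence every cover of a fibre of $\cC\to B$ extends to $\cC$. The monodromy of a cover is a character of $H_1(\cC_b;\Z/r)=J$. The cover is connected precisely when this character has order $r$.

\begin{theorem} \label{thm_fourier}
Let $\rho$ be a character of $J$ of order $r$ and fix a class $\sigma$. For a suitable connected cover of $\cC$, the local system $\det\bH$ is trivial on $B$ and
\[ \widehat{W}(\rho):=\sum_{\eta\in J}\rho(\eta)\,W_{\sigma+\eta} \]
is a nonzero multiple of $w$. In particular $\widehat{W}(\rho)\neq 0$.
\end{theorem}

\begin{proof}
Take any connected cover of $\cC$ which is connected on the fibres. It determines a local system $\cL$ on the relative Picard space, whose fibre at $\mathcal{O}(\sum n_ix_i)$ is $\bigotimes_i L_{x_i}^{\otimes n_i}$. In large degrees $\cL$ is obtained by descent from the symmetric powers of $\cC$, and it extends multiplicatively to all degrees. We also write $\cL$ for its pull-back to the symmetric powers, and $\cL_\omega$ for its restriction to the section $\omega$.

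Let $X:=\Sym^N(\cC/B)$ and let $Q\subset X$ be the $\PP^{g-1}$-bundle of canonical divisors. It is the scheme-theoretic preimage of the section $\omega$ and has codimension $g-1=N/2$. Since $\cL\otimes\cL_\omega^{-1}$ is trivialised along $Q$, there is a cycle class
\[ [Q]\in H^N(X;\cL\otimes\cL_\omega^{-1}). \]
This is Schoen's cycle \cite{Sch}. It is nonzero on each fibre. Indeed, the differential of the Abel-Jacobi map identifies the normal bundle of $Q$ in a fibre with the kernel of a surjection $\mathcal{O}^{\oplus g}\to\mathcal{O}(1)$. The intersection number of $[Q]$ with the corresponding class for $L^{-1}$ is therefore $(-1)^{g-1}$.

On the fibre power $\cC^N$, the only fibrewise cohomology of $L^{\boxtimes N}$ is $\bH^{\otimes N}$, in degree $N$. A class of degree $N$ is thus determined by its restriction to the fibres. The part invariant under permutations is $\det\bH$. It follows that there is an isomorphism $\det\bH\cong\cL_\omega$ under which $[Q]$ pulls back to $\xi_1\cdots\xi_N$, where $\xi_i$ comes from the $i$th factor.

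Now consider the map
\[ \iota:\Sym^k(\cC/B)\to X,\qquad D\mapsto rD. \]
The local system $\iota^*\cL=\cL^{\otimes r}$ is trivialised. The pull-back of $\iota^*[Q]$ to $\cC^k$ is $\xi_1^r\cdots\xi_k^r$, and so $w$ is $k!$ times the push-forward of $\iota^*[Q]$ to $B$. Multiplication by $r$ is \'etale on the Picard space, so $\iota^{-1}(Q)$ is the disjoint union of the spaces $P_{\sigma+\eta}$. These are smooth of codimension $g-1$. Hence $\iota$ is transverse to $Q$, and
\[ w=k!\sum_{\eta\in J}t_{\sigma+\eta}\,[P_{\sigma+\eta}]. \]
Here $t_{\sigma+\eta}$ is the flat trivialisation of $\cL_\omega^{-1}$ obtained by writing $\omega$ as an $r$th power by means of $\cS_{\sigma+\eta}$.

Multiplication by $r$ takes a path from $\sigma$ to $\sigma+\eta$ to a loop whose class in $H_1(\cC_b;\Z/r)$ is $\eta$. The ratio $t_{\sigma+\eta}/t_\sigma$ is thus the monodromy of $L^{\pm1}$ along $\eta$, with a fixed sign. We choose the cover so that this ratio is $\rho(\eta)$.

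Finally, by the Grothendieck-Riemann-Roch theorem the class $c_m(-R\pi_*\cS_{\sigma+\eta})$ is a polynomial in the $\kappa_i$ which does not depend on $\eta$. As $\rho$ is nontrivial, Lemma \ref{lem_witten} gives
\[ \widehat{W}(\rho)=-r\sum_\eta\rho(\eta)[P_{\sigma+\eta}], \]
which is a nonzero multiple of $w$. The map $B\to\cH_{g,0,0}$ is proper, \'etale and surjective, so $w\neq 0$ on $B$ by Theorem \ref{thm_nonzero}.
\end{proof}

\subsection{Applications}

Call a class on $\cM_g^{1/r}$ \emph{tautological} if it is a polynomial in the $\kappa_i$ on each connected component. Consider any class on the compactified spin moduli space which is built from boundary strata, $\kappa$ classes and the Chern characters of the complexes $R\pi_*\cS^{\otimes j}$. Its restriction to $\cM_g^{1/r}$ is tautological in this sense.

\begin{theorem} \label{thm_witten}
Let $r\geq 3$, $g>1$ and $g\equiv 1\bmod r$. Then Witten's class $W\in H^{2m}(\cM_g^{1/r};\Q)$ is not tautological. Indeed, it is not pulled back from $\cM_g^{1/s}$ for any proper divisor $s$ of $r$.
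\end{theorem}

\begin{proof}
Suppose that $W$ is pulled back along the map $\cS\mapsto\cS^{\otimes r/s}$. Then $W_{\sigma+\eta}=W_\sigma$ for all $\sigma$ and all $\eta\in sJ$. A character $\rho$ of order $r$ is nontrivial on $sJ$, so $\widehat{W}(\rho)=0$. This contradicts Theorem \ref{thm_fourier}.

By \cite{Jar}, the space $\cM_g^{1/r}$ is connected when $r$ is odd. When $r$ is even it has two components, distinguished by the parity of $\cS^{\otimes r/2}$. A tautological class is therefore pulled back from $\cM_g$ in the first case and from $\cM_g^{1/2}$ in the second.
\end{proof}

\begin{rem}
For odd $r$, the theorem covers every genus $g>1$ in which unmarked $r$-spin curves exist. If marked points are allowed, the phenomenon is easier to see. With $2g-2$ markings of weight one, the locus on which the spin bundle has a section lies over Schoen's cycle, and it can be studied on a single curve. The content of Theorem \ref{thm_nonzero} is that it persists when there are no markings.
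\end{rem}

The mapping class group $\Mod_g$ permutes the finite set of $r$-spin structures on a closed surface. Let $\Mod_g\langle r\rangle$ denote the kernel of this action.

\begin{theorem} \label{thm_stable}
Let $r\geq 3$ be odd, $g>1$ and $g\equiv 1\bmod r$. In degree $(2g-2)(r-2)/r$, the cokernel of
\[ H^\bullet(\Mod_g;\Q)\to H^\bullet(\Mod_g\langle r\rangle;\Q) \]
has dimension at least $r^{2g}\prod_{p\mid r}(1-p^{-2g})$, the product being taken over primes. In particular, for $r=3$ it has dimension at least $3^{2g}-1$ in degree $(2g-2)/3$.
\end{theorem}

\begin{proof}
The space $\cM_g^{1/r}$ has the same rational cohomology as the finite covering of $\cM_g$ which parametrises isomorphism classes of spin structures. So the classes $W_\sigma$ come from $H^{2m}(\Mod_g\langle r\rangle;\Q)$, where $\Mod_g$ permutes them as it permutes the $\sigma$.

A spin structure may be described by its winding numbers modulo $r$. By \cite{Chi}, a bounding pair map of genus one acts on all spin structures as translation by $\pm2$ times the homology class of its curves. Since $r$ is odd, these translations generate $J$. For each character $\rho$ of order $r$, the class $\widehat{W}(\rho)$ is nonzero by Theorem \ref{thm_fourier}, and it is an eigenvector of the translations. The eigencharacters are distinct and nontrivial. These classes are therefore linearly independent modulo the invariant ones. The number of characters of $J$ of order $r$ is $r^{2g}\prod_{p\mid r}(1-p^{-2g})$.
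\end{proof}

\begin{rem}
We have not shown that $(2g-2)/3$ is the first degree in which $\Mod_g\langle 3\rangle$ acquires new classes. It would be interesting to know whether, for large $g$, any subgroup of finite index acquires them in a lower degree.
\end{rem}

\end{document}
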